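\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bs}{\operatorname{\mathfrak{bs}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

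\title[Hyperbolicity of very general adjoint hypersurfaces]{Algebraic hyperbolicity of very general adjoint hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification}: 32Q45, 14C20, 14F18, 14J70.\\
\mbox{\hspace{11pt}}{\it Key words}: algebraic hyperbolicity, geometric genus, adjoint linear systems, multiplier ideals}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension $n\ge 2$ and let $L$ be an ample line bundle on $X$. We prove the conjecture of Moraga and Yeong that a very general member $D$ of $|K_X+mL|$ is algebraically hyperbolic for $m\ge 3n+1$. More precisely, a curve on $D$ of geometric genus $g$ and of degree $e$ with respect to $L$ satisfies $2g-2\ge\left(m-3n-1+\frac 2n\right)e$. Nothing is assumed about the sections of $L$ or about the tangent bundle of $X$. The main step is a lower bound for the degree of the quotients of low rank of the kernel bundle of $K_X+mL$ along an arbitrary curve.
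\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $n\ge2$ and let $L$ be an ample line bundle on $X$. For which $m$ is a \emph{very general} member $D$ of $|K_X+mL|$ algebraically hyperbolic? Following Demailly \cite{De}, this means that for some $\epsilon>0$ one has $2g(C)-2\ge\epsilon\deg f^*L$ for every non--constant map $f:C\to D$ from a smooth projective curve.

For $n=2$ the adjunction formula shows that $m\ge7$ is enough, and plane cubics show that $m=6$ is not.

For $X=\PP^n$ the answer is also known, by work of Clemens, Ein, Xu, Voisin, Coskun--Riedl, Yeong, Lou--Zhao and others (see \cite{Cl,Ein,Xu,Vo,CR,Ye,LZ}). A very general hypersurface of degree $d$ is algebraically hyperbolic if and only if $d\ge5$ for $n=3$, and if and only if $d\ge 2n-2$ for $n\ge4$. Since $d=m-n-1$, a bound valid for all $(X,L)$ must be at least $3n-1$.

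Moraga and Yeong conjectured that $m=3n+1$ works for every $(X,L)$ (see \cite[Conj.~1.1]{MY}), and they proved this for toric varieties. Kwon and Seo \cite{KS} proved it for spherical varieties with smooth orbit closures. Ito, Moraga, Raychaudhury and Yeong \cite{IMRY} treated several classes of varieties whose tangent bundle has some positivity, among them abelian varieties (see also \cite{Ca}). These results rest on the special geometry of $X$. In general $L$ need not have any section, and even the freeness of $|K_X+(3n+1)L|$ has been established in all dimensions only recently (see \cite{Han,OA}).

We prove the conjecture in full (see Theorem \ref{thm:main}). For all $m\ge3n+1$, and for $D$ and $f$ as above, we obtain
\[
2g(C)-2\ge\Big(m-3n-1+\frac2n\Big)\deg f^*L .
\]

In \S\ref{sec:bound} we reduce this to a statement about a single curve $f:C\to X$. The reduction is the classical one of Clemens, Ein and Voisin. When $D$ moves, the curve moves with it, and the sections of $K_X+mL$ generate a subsheaf $E$ of its normal sheaf, of rank at most $n-1$. What one needs is a lower bound for $\deg E$ (see Theorem \ref{thm:quot}). On $\PP^n$ it comes from the fact that the kernel bundle of $\cO(d)$, twisted by $\cO(1)$, is globally generated. No such fact is available for an arbitrary ample $L$.

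We work instead on $X\times C$. In \S\ref{sec:direct} we show that $\deg E$ is large if the graph $\sigma$ of $f$ is a log canonical center of a pair which has small degree along $C$, and which can be made non log canonical at many points of $\sigma$. In \S\ref{sec:cut} we construct such pairs by cutting down log canonical centers, until the center is $\sigma$ or a surface containing $\sigma$. These two cases are dealt with in \S\ref{sec:last}. The second one is where the constant $3n$ comes from, and it requires an estimate on Zariski decompositions which loses nothing.

Several of our tools come from the literature on Fujita's freeness conjecture and on K--stability. Specializing from general points of a center is the idea of Angehrn and Siu (see \cite{AS,Ko}). The quantity that we follow along the induction is a weighted form of Helmke's local discrepancy \cite{He}. Divisors attached to bases of sections were introduced by Fujita and Odaka \cite{FO}, and bases adapted to two filtrations were exploited by Abban and Zhuang \cite{AZ}. Such bases, together with the compactness of flag varieties, also drive the proof of Fujita's freeness conjecture in \cite{OA}.

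Some questions remain open. Moraga and Yeong expect that the sharp bound is $3n$ for $n=3$ and $3n-1$ for $n\ge5$, and our estimates do not reach these values. We also say nothing about the Kobayashi hyperbolicity of $D$.

\subsection*{Notation and conventions}
The ground field is $\mathbb C$. We write line bundles additively and mostly omit pullbacks. Our reference for multiplier ideals and Nadel vanishing is \cite[Ch.~9]{La}.

A \emph{valuation} $v$ on a smooth variety $Y$ is the order of vanishing along a prime divisor over $Y$. Its log discrepancy is $A(v)$, and its center is a closed subvariety of $Y$. A \emph{product} is a formal expression $\fA=\prod\fa_i^{w_i}$, where the $\fa_i$ are finitely many non--zero ideal sheaves and the $w_i\ge 0$ are real. We set $v(\fA)=\sum w_iv(\fa_i)$, and $\cJ(\fA)$ is the multiplier ideal. Effective $\RR$--divisors are regarded as products of principal ideals. The product $\fA$ is \emph{lc} at a point $x$, closed or not, if $v(\fA)\le A(v)$ for all $v$ whose center contains $x$. It is \emph{klt} at $x$ if all these inequalities are strict.

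A \emph{linear series} $U$ is a non--zero finite dimensional space of sections of a line bundle, and $\bs(U)$ is its base ideal. The ideal sheaf of a subvariety $W$ is $I_W$.

\section{Preliminaries}\label{sec:prel}

In this section $Y$ is any smooth projective variety. We shall use the following known facts.

\begin{enumerate}
\item[(P1)] For non--zero ideals $\fa,\fn,\fc$ one has
\[
\cJ\big((\fa+\fn)^w\fc^{w'}\big)=\sum_{0\le\mu\le w}\cJ\big(\fa^{w-\mu}\fn^{\mu}\fc^{w'}\big)
\]
(see \cite[Thm.~3.2]{Ta} and \cite[Cor.~2]{JM}).
\item[(P2)] In an algebraic family of products with fixed exponents and with a marked closed point, the locus where the product is not lc at the marked point is Zariski closed (see \cite{DK} and \cite[\S9.5.D]{La}). The case of real exponents follows from the rational one, since the family has simultaneous log resolutions over the strata of a finite stratification.
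\item[(P3)] For a log canonical pair with real coefficients, the intersection of two lc centers is a union of lc centers, and minimal lc centers are normal (see \cite[Thm.~9.1]{Fn}).
\end{enumerate}

The next lemma says that terms of higher order along a log canonical place can be discarded.

\begin{lem}\label{lem:initial}
Let $x$ be a point of the center of a valuation $v$. Let $\fa_i\ne0$ and $\fn_i$ be ideals with $v(\fn_i)>v(\fa_i)$, where $\fn_i=0$ is allowed, and assume $\sum w_iv(\fa_i)\ge A(v)$. If $\prod(\fa_i+\fn_i)^{w_i}$ is lc at $x$, then so is $\prod\fa_i^{w_i}$.
\end{lem}

\begin{proof}
We may assume that all $w_i>0$. For positive rational numbers $w_i'<w_i$ the product $\prod(\fa_i+\fn_i)^{w'_i}$ is klt at $x$. Apply (P1) to one factor at a time, keeping the exponents rational, as we may since klt is an open condition. We find $\mu_i\in[0,w_i']$ such that $\prod\fa_i^{w_i'-\mu_i}\fn_i^{\mu_i}$ is klt at $x$, with $\mu_i=0$ if $\fn_i=0$. Testing with $v$, which has integer values, we get
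\[
\sum\mu_i<A(v)-\sum w_i'v(\fa_i)\le\sum(w_i-w_i')\,v(\fa_i).
\]
Thus $\mu_i\to0$ as the $w_i'$ tend to the $w_i$. Since $\prod\fa_i^{w_i'-\mu_i}$ is klt at $x$, the assertion follows.
\end{proof}

\subsection{Bases and flags}
Let $U$ be a linear series of dimension $u$. A basis of $U$ is \emph{adapted} to a filtration if each subspace of the filtration is spanned by part of the basis. Any two filtrations have a common adapted basis (see \cite[Lemma 3.1]{AZ}).

A valuation $v$ defines the filtration $U^\lambda=\{s\in U: v(s)\ge\lambda\}$. We let $S_U(v)$ be the maximum of $\sum v(s_i)$ over all bases $(s_i)$ of $U$. It is attained by the bases adapted to this filtration, which we call adapted to $v$.

For a complete flag $\cF: U=F^0\supset\dots\supset F^{u-1}\supset0$ we set $\fa(\cF)=\prod_i\bs(F^i)$. The subspaces $(F^i\cap U^\lambda)+U^{\lambda+1}$ form another complete flag $\cF^v$, which refines the filtration of $v$.

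\begin{defi}
A \emph{system} $\cU$ is a finite collection of linear series $U_\alpha$ with real weights $w_\alpha\ge0$. We set $S(v)=\sum w_\alpha S_{U_\alpha}(v)$. A \emph{member} of $\cU$ is a divisor $\Delta=\sum_\alpha w_\alpha\sum_i{\rm div}(s_{\alpha,i})$, where $(s_{\alpha,i})_i$ is a basis of $U_\alpha$. A \emph{flag} $\cF$ of $\cU$ is a choice of a complete flag $\cF_\alpha$ in each $U_\alpha$. We set
\[
\fA(\cF)=\prod_\alpha\fa(\cF_\alpha)^{w_\alpha}\qquad\text{and}\qquad
\fA_v=\prod_{\alpha,i}\bs\big(U_\alpha^{v(s_{\alpha,i})}\big)^{w_\alpha},
\]
where the bases in the second formula are adapted to $v$.
\end{defi}

One has $v(\Delta)\le S(v)$ and $v(\fA(\cF))\le S(v)$. Moreover $v(\fA(\cF^v))=v(\fA_v)=S(v)$.

\begin{lem}\label{lem:sort}
Let $x$ be a point of the center of $v$ and let $\fc$ be a product with $S(v)+v(\fc)\ge A(v)$. If $\fA(\cF)\,\fc$ is not lc at $x$, then neither is $\fA(\cF^v)\,\fc$.
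\end{lem}

\begin{proof}
In each $U=U_\alpha$ take a basis adapted to both $v$ and the flag, numbered so that $F^i=\langle s_j:j\ge i\rangle$. Put $\lambda_i=v(s_i)$, $\fa_i=\bs(F^i\cap U^{\lambda_i})$ and $\fn_i=\bs(U^{\lambda_i+1})$, the latter being $0$ if $U^{\lambda_i+1}=0$. Then $v(\fn_i)>v(\fa_i)=\lambda_i$, and the base ideals of the terms of $\cF^v$ are the $\fa_i+\fn_i$. Suppose that $\fA(\cF^v)\,\fc$ is lc at $x$. By Lemma \ref{lem:initial} it stays lc when each $\fa_i+\fn_i$ is replaced by $\fa_i$. Since $\fa_i\subseteq\bs(F^i)$, the product $\fA(\cF)\,\fc$ is lc at $x$ as well.
\end{proof}

\begin{cor}\label{cor:sort}
Let $v$ be a valuation with center $W$.

{\rm (i)} Assume $S(v)=A(v)$, and let $\fa$ be an ideal with $v(\fa)=0$. If $\fA(\cF)\,\fa^w$ is not lc at $x\in W$, then neither is $\fA(\cF^v)(\fa+I_W)^w$.

{\rm (ii)} Assume $S(v)+v(\fc)=A(v)$. For $j=1,2$, let $\cF_j$ be a flag such that $\fA(\cF_j)\,\fc$ is not lc at any point of a set $\Sigma_j\subset W$. Then there is a member $\Delta$ adapted to $v$ such that $\Delta\cdot\fc$ is not lc at any point of $\Sigma_1\cup\Sigma_2$.
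\end{cor}

\begin{proof}
For (i), apply Lemma \ref{lem:sort} and then Lemma \ref{lem:initial} with $\fn=I_W$. For (ii), apply Lemma \ref{lem:sort} and take bases adapted to both $\cF_1^v$ and $\cF_2^v$.
\end{proof}

\subsection{The center of a system}
Fix a subvariety $\sigma\subsetneq Y$ with generic point $\eta$. We say that $\cU$ is \emph{lc} if $S(v)\le A(v)$ for all $v$ whose center contains $\sigma$, i.e., if all members of $\cU$ are lc at $\eta$. Such a $v$ is \emph{tight} if $S(v)=A(v)$.

\begin{lem}\label{lem:center}
{\rm (i)} Given the series $U_\alpha$ and an ideal $\fc\neq0$, there is a finite set $\cV$ of valuations, with centers containing $\sigma$, with the following property. For any weights $w_\alpha\ge0$ and any $\gamma\ge0$, if the inequality $S(v)+\gamma v(\fc)\le A(v)$ holds on $\cV$, then it holds for all $v$ whose center contains $\sigma$.

{\rm (ii)} If $\cU$ is lc and has a tight valuation, then there is a smallest one among the centers of tight valuations, and it is normal at $\eta$.
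\end{lem}

\begin{proof}
(i) The bases $(s_{\alpha,i})$ are parameterized by a variety. Over the strata of a finite stratification there are simultaneous log resolutions of $\fc$ and of the divisors of the $s_{\alpha,i}$. The relevant prime divisors $v$ on these resolutions give only finitely many vectors $\big(A(v),v(\fc),(v(s_{\alpha,i}))\big)$. For each vector which occurs for some $v$ with center containing $\sigma$, put one such $v$ in $\cV$. If the inequality holds on $\cV$, then $\Delta\cdot\fc^\gamma$ is lc at $\eta$ for every member $\Delta$, which is the assertion.

(ii) Two tight valuations are lc places of a member adapted to both. Conversely, an lc place of a member is tight if its center contains $\sigma$. Now apply (P3) in a neighborhood of $\eta$.
\end{proof}

The subvariety in (ii) is called the \emph{center} of $\cU$. If there is no tight valuation, the center is $Y$.

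If $\cU$ is lc and $\fc\subseteq I_\sigma$, the \emph{threshold} of $\fc$ is the largest $\gamma$ for which the inequality in (i) holds. By (i) it is \emph{computed} by a valuation $v$, meaning that $v(\fc)>0$ and $S(v)+\gamma v(\fc)=A(v)$.

\section{The genus bound}\label{sec:bound}

From now on $X$ is a smooth projective variety of dimension $n\ge2$, $L$ is ample on $X$, and $m\ge3n+1$. We set
\[
N=K_X+mL\qquad\text{and}\qquad V=H^0(X,N).
\]
The bundle $N$ is globally generated. Indeed, this holds for all $m\ge2n$ by \cite[Thm.~1.1]{Han}, and for all $m\ge n+1$ by \cite{OA}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $D\in|K_X+mL|$ be very general. Then every non--constant map $f:C\to D$ from a smooth projective curve of genus $g$ satisfies
\[
2g-2\ge\Big(m-3n-1+\frac2n\Big)\deg f^*L .
\]
In particular $D$ is algebraically hyperbolic.
\end{thm}

For $n=2$ the curve $D$ is smooth and irreducible, and $K_X+3L$ is nef. Hence $2g(D)-2\ge(m-6)L\cdot D$, and the theorem follows from the Riemann--Hurwitz formula. So we assume $n\ge3$ in the sequel.

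\subsection{A reduction step}
We deduce Theorem \ref{thm:main} from a statement in which $D$ does not appear.

\begin{thm}\label{thm:quot}
Let $f:C\to X$ be a non--constant map from a smooth projective curve, and set $e=\deg f^*L$. Let $E$ be a quotient bundle of $V\otimes\cO_C$ of rank at most $n-1$, through which the evaluation map $V\otimes\cO_C\to f^*N$ factors. Then
\[
\deg E\ge\Big(m-2n-1+\frac2n\Big)e .
\]
\end{thm}

\begin{lem}
Theorem \ref{thm:quot} implies Theorem \ref{thm:main}.
\end{lem}

\begin{proof}
The pairs formed by a section $s\in V$ and a non--constant map from a curve to $\{s=0\}$ lie in countably many families. We discard the families which do not dominate $V$. So let $g$ and $e$ be the genus and the degree of a map to a very general $D$. Then there are an irreducible variety $B$ with an \'etale map $b\mapsto s_b$ to $V$, a smooth family $\mathcal C\to B$ of projective curves of genus $g$, and a morphism $\Phi:\mathcal C\to X$ which maps each fibre $C_b$ to $\{s_b=0\}$ with $L$--degree $e$.

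Let $Z$ be a projective desingularization of the closure of $\Phi(\mathcal C)$, and set $k=\dim Z$. If $k=n$ we take $Z=X$. The rational map $\mathcal C\dashrightarrow Z$ is defined in codimension one, so it is a morphism after shrinking $B$.

Fix a general $b\in B$ and consider $f:C=C_b\to Z$. Let $\mathcal N$ be the quotient of $f^*T_Z/T_C$ by its torsion. It has rank $k-1$, and
\[
\deg\mathcal N\le 2g-2-\deg f^*K_Z .
\]
The normal bundle of $C$ in $\mathcal C$ is $V\otimes\cO_C$. The differential of $\Phi$ gives a generically surjective map $\nu:V\otimes\cO_C\to\mathcal N$. Let $E$ be its image.

Since $s_b$ vanishes along $f(C)$, its differential induces a map $ds_b:\mathcal N\to f^*N$. Differentiating the identity $s_b\circ\Phi|_{C_b}=0$ in the direction $s\in V$ gives $ds_b(\nu(s))=-f^*s$. Hence the evaluation map factors through $E$, and
\begin{equation}\label{eq:red}
2g-2\ge\deg f^*K_Z+\deg E .
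\end{equation}

We claim that $\deg f^*K_Z\ge-ne$, unless $k=n$ and $(X,L)=(\PP^n,\cO(1))$. If $k=n$, then $K_X+nL$ is nef with that single exception (see \cite{Fu}). Let $k<n$. Since $L$ is nef and big on $Z$, Kawamata--Viehweg vanishing shows that $h^0(K_Z+jL)$ is a non--zero polynomial of degree $k$ in $j\ge1$. So $K_Z+jL$ is effective for some $j\le k+1\le n$. The curves $C_b$ cover $Z$, and the claim follows. Together with \eqref{eq:red} and Theorem \ref{thm:quot}, it gives the required bound.

In the exceptional case, the kernel of $V\otimes\cO_{\PP^n}\to N$ becomes globally generated after twisting by $\cO(1)$. Thus $\deg E\ge\deg f^*N-(n-2)e$, and \eqref{eq:red} gives the stronger bound $2g-2\ge(m-3n)e$ of \cite{Cl}.
\end{proof}

\subsection{Strategy of the proof}\label{ssec:strategy}
The rest of the paper is the proof of Theorem \ref{thm:quot}. We set
\[
c=n-1\ge2,\qquad Y=X\times C,\qquad \pi:Y\to C .
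\]
We let $F$ be the fibre of $\pi$ over a fixed point $o\in C$. We let $\sigma\subset Y$ be the graph of $f$, with generic point $\eta$, and $\sigma(p)$ its point over $p\in C$.

Let $M$ be the kernel of $V\otimes\cO_C\to f^*N$ and let $Q$ be the kernel of $E\to f^*N$. Then $Q$ is a quotient of $M$ of rank $r\le c-1$. We denote by $-\mu_1,\dots,-\mu_r$ the slopes of the Harder--Narasimhan filtration of $Q$, each repeated according to the rank of the corresponding factor.

In \S\ref{ssec:const} we shall define a number $\kappa<2n+1-\frac2n$ which depends only on $n$. It suffices to prove that
\begin{equation}\label{eq:goal}
\deg E\ge(m-\kappa)e-5 .
\end{equation}
Indeed, $\deg E$ and $e$ are both multiplied by the degree when we pass to a finite cover of $C$, so the term $-5$ can then be removed.

To prove \eqref{eq:goal} we look for a product on $Y$, of class $\tau L+HF$ with $\tau<m$, for which $\sigma$ is an lc center. By Proposition \ref{prop:key}, each unit of $\tau$ lowers our bound for $\deg E$ by $e$, and each unit of $H$ lowers it by at most $c$. On the other hand, each point of $\sigma$ at which the product can be made non lc raises the bound by $1$. The main point is to find enough such points to make up for all of this loss except $\kappa e$.

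\section{Direct images}\label{sec:direct}

In this section $m$ can be any positive integer for which $N$ is globally generated.

An \emph{admissible product} is a product $\fA=\prod\bs(U_i)^{w_i}$, given together with linear series $U_i\subseteq H^0(Y,k_iL+\pi^*B_i)$. Its \emph{class} is $(\tau,H)=\big(\sum w_ik_i,\sum w_i\deg B_i\big)$. A \emph{specialization} of $\fA$ is obtained by replacing each $U_i$ by a non--zero subspace, so it has the same class. For a system made of series of this kind, all members and all products $\fA_v$ have the same class, which we call the class of the system. The members adapted to $v$ are specializations of $\fA_v$.

We fix $k_0$ such that $I_\sigma$ is the base ideal of a series in $|k_0(L+F)|$. For an admissible $\fA$ we set
\[
V(\fA)=\pi_*\big(N\otimes\cJ(\fA)\big)\subseteq V\otimes\cO_C .
\]
The following is a form of the semipositivity of direct images of adjoint sheaves.

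\begin{lem}\label{lem:nef}
If $\fA$ has class $(\tau,H)$ with $\tau<m$, then every quotient bundle of $V(\fA)$ has slope at least $-H$.
\end{lem}

\begin{proof}
Suppose not. By the Barton--Kleiman criterion \cite[Prop.~6.1.18]{La} there are a finite cover $\phi:C'\to C$ and a quotient line bundle $B^{-1}$ of $\phi^*V(\fA)$ with $\deg B>H\deg\phi$. Let $\fA'$ be the pullback of $\fA$ to $Y'=X\times C'$. Then $\cJ(\fA')\subseteq\cJ(\fA)\cO_{Y'}$, with equality where $\phi$ is \'etale. Hence $V(\fA')$ is a subsheaf of $\phi^*V(\fA)$ of the same rank, and it has a non--zero map to $B^{-1}$.

By Serre duality $H^1(C',V(\fA')\otimes K_{C'}\otimes B)\neq0$. This group injects into $H^1\big(Y',(K_{Y'}+mL+B)\otimes\cJ(\fA')\big)$, which is zero by Nadel vanishing.
\end{proof}

\begin{prop}\label{prop:key}
Let $\fA$ be an admissible product of class $(\tau,H)$ with $\tau<m$. Let $v$ be a valuation with center $\sigma$ and $v(\fA)=A(v)$, and let $R\ge0$ be an integer. Suppose that for general $p_1,\dots,p_R\in C$ there is a specialization $\fA'$ of $\fA$ which is lc at $\eta$ and is not lc at any of the points $\sigma(p_j)$. Then
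\[
\deg E\ge R+(m-\tau)e-1-H-\sum_{\mu_i\le H}\mu_i .
\]
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\fB$ be a specialization of $\fA$ which is lc at $\eta$. For instance $\fA$ itself is one, by the hypothesis. Then $v(\fB)=A(v)$. For small $\epsilon>0$ the ideal $\cJ(\fB^{1-\epsilon})$ does not depend on $\epsilon$ and is trivial at $\eta$. Put $V_\fB=V(\fB^{1-\epsilon})$.

Let $\gamma_\epsilon>0$ be the largest number such that $\fB_\epsilon=\fB^{1-\epsilon}I_\sigma^{\gamma_\epsilon}$ is lc at $\eta$. Testing with $v$ shows that $\gamma_\epsilon\to0$ as $\epsilon\to0$, so the class of $\fB_\epsilon$ tends to $(\tau,H)$. The ideal $\cJ(\fB_\epsilon)$ agrees with $\cJ(\fB^{1-\epsilon})$ off $\sigma$, and it equals $I_\sigma$ at $\eta$. By Nadel vanishing, $R^1\pi_*(N\otimes\cJ(\fB_\epsilon))=0$. Therefore the evaluation map $V_\fB\to f^*N$ is non--zero, and its kernel $V_\fB\cap M$ contains $V(\fB_\epsilon)$ as a subsheaf of the same rank.

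Let $\cL_\fB\subseteq f^*N$ be the image of $V_\fB$. Applying Lemma \ref{lem:nef} and letting $\epsilon\to0$, we find that $\deg\cL_\fB\ge-H$, and that all quotient bundles of $V_\fB\cap M$ have slope at least $-H$.

\emph{Step 2.} The inclusion $\cL_\fA\subseteq f^*N$ is an isomorphism at the general points $p_j$. On the other hand $\cL_{\fA'}\subseteq\cL_\fA$, and $\cL_{\fA'}\to f^*N$ vanishes at each $p_j$, because $\fA'^{\,1-\epsilon}$ is not klt at $\sigma(p_j)$. Hence
\[
\deg\cL_\fA\ge R+\deg\cL_{\fA'}\ge R-H .
\]

\emph{Step 3.} Let $Q'\subseteq Q$ be the part of the Harder--Narasimhan filtration with slopes at least $-H$. By Step 1, $V_\fA\cap M$ maps to zero in $Q/Q'$. So $V_\fA\to E/Q'$ factors through $\cL_\fA$, and $\cL_\fA\to E/Q'$ is injective. Its cokernel is globally generated, hence has non--negative degree. This gives
\begin{equation}\label{eq:weak}
\deg E=\deg(E/Q')+\deg Q'\ge R-H-\sum_{\mu_i\le H}\mu_i .
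\end{equation}

\emph{Step 4.} Take a small rational $\epsilon>0$ and put $w=m-\tau-\epsilon$. Let $q$ be large and divisible. We multiply $\fA$ by the trivial base ideal of the complete series $|q(L+\epsilon F)|$, with exponent $w/q$. The class becomes $(m-\epsilon,H+w\epsilon)$.

The complete series restricts onto a complete series of degree $q(e+\epsilon)$ on $\sigma$. So, given $\lfloor we\rfloor$ further points $p\in C$, it has a section $\psi$ such that $\psi|_\sigma$ is non--zero and vanishes to order at least $k=\lfloor q/w\rfloor+1$ at each of them. The product $\fA'(\psi)^{w/q}$ is lc at $\eta$.

If $z$ is a local parameter at such a point $p$, then $\psi\in(z^k)+I_\sigma$ near $\sigma(p)$. Were $\fA'(\psi)^{w/q}$ lc at $\sigma(p)$, so would be $\fA'(z^k)^{w/q}$, by Lemma \ref{lem:initial} applied to $v$. This is absurd, since $kw/q>1$. Thus \eqref{eq:weak} holds with $R+\lfloor we\rfloor$ in place of $R$ and $H+w\epsilon$ in place of $H$. Now let $\epsilon\to0$.
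\end{proof}

\section{Cutting down the center}\label{sec:cut}

\subsection{Some constants}\label{ssec:const}
Put $\beta_d=(1+1/d)^d$ and define the rational numbers
\[
y_1=n,\qquad y_2=\frac83-\frac2n,\qquad y_d=\frac{\beta_{d+1}}{\beta_{d-1}}\quad(d\ge3),\qquad\kappa=y_1+\dots+y_n .
\]
Since $\beta_2\beta_3=16/3$, we have
\begin{equation}\label{eq:prod}
\frac{2\,y_1\cdots y_d}{c}=\varrho\,\beta_d\beta_{d+1}\quad\text{for }d\ge2,\qquad\text{where }\varrho=\frac{4n-3}{4n-4}>1 .
\end{equation}

\begin{lem}\label{lem:kappa}
One has $\kappa<2n+1-\frac2n$.
\end{lem}

\begin{proof}
We have to show that $\sum_{d\ge3}(y_d-1)<1/3$. Since $y_d>1$, one has $y_d-1\le\log y_d+\frac12(y_d-1)^2$. The logarithms telescope:
\[
\sum_{d\ge3}\log y_d=2-\log(16/3)<0.3261 .
\]
Next, $(y_3-1)^2=(49/576)^2<0.0073$. The derivative of $x\log(1+1/x)$ is $\log(1+1/x)-\frac1{x+1}\le\frac1{2x(x+1)}$. Integrating from $d-1$ to $d+1$ gives $y_d^2\le1+\frac2{(d-1)(d+2)}$, whence $y_d-1\le\frac1{(d-1)(d+2)}$. Therefore
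\[
\sum_{d\ge4}(y_d-1)^2\le\frac{10}9\sum_{d\ge4}\frac1{(d-1)d(d+1)(d+2)}=\frac1{162}<0.0062 .
\]
The total is less than $0.3261+0.00675<1/3$.
\end{proof}

We fix $\epsilon_0\in(0,1)$ such that
\begin{equation}\label{eq:eps}
(1-\epsilon_0)^2\varrho^{1/(n+1)}>1 .
\end{equation}

\subsection{The linear series}

\begin{lem}\label{lem:series}
Let $2\le d\le n$. For all large $q$ there is a subspace $U_d\subseteq H^0(X,qL)$ of dimension at least $(1-\epsilon_0)q^d/d!$ with the following property. No non--zero element of $U_d$ vanishes on a $d$--dimensional lc center of an effective $\RR$--divisor $\Delta\equiv\tau L$ with $\tau\le\kappa+1$.
\end{lem}

\begin{proof}
Here an lc center is the center $W$ of a valuation $v$ with $v(\Delta)=A(v)$, such that $\Delta$ is lc at the generic point of $W$. For $d=n$ there are none, and we take $U_n=H^0(X,qL)$. Let $d<n$.

The subvarieties $W$ form a bounded family. Indeed, let $kL\otimes I_W$ be globally generated. For small $\epsilon>0$, $W$ is an irreducible component of the zero locus of $\cJ=\cJ(\Delta^{1-\epsilon}I_W^{1/k})$. Fix $m_0$ with $m_0L$ very ample, and an integer $m_1>\kappa+2+nm_0$. By Nadel vanishing and Castelnuovo--Mumford regularity, $(K_X+m_1L)\otimes\cJ$ is globally generated. So $W$ is a component of the base locus of a subsystem of the fixed system $|K_X+m_1L|$.

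Thus the $W$ lie in a family of $d$--dimensional subvarieties parameterized by a scheme of finite type, of dimension $\ell$ say. Since $L^d\cdot W\ge1$, for large $q$ all the restriction maps $H^0(X,qL)\to H^0(W,qL)$ have rank at least $(1-\epsilon_0/2)q^d/d!$. Consider subspaces of dimension $\lceil(1-\epsilon_0)q^d/d!\rceil$. Those on which a given restriction map is not injective have codimension greater than $\ell$ in the Grassmannian, if $q$ is large. Hence a general subspace has the required property.
\end{proof}

We fix a large $q$ and spaces $U_2,\dots,U_n$ as in the lemma. How large $q$ must be is specified in the proof of Proposition \ref{prop:test}, and depends only on $(X,L)$ and on the genus $g$ of $C$.

Our construction depends on a real parameter $\theta\in[e,\theta_1]$, which governs the degree along $C$. The upper limit $\theta_1$ will be chosen in Lemma \ref{lem:theta}. Take an integer $k_1>q\theta_1$. For $0\le k\le k_1$ set
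\[
U_{d,k}=U_d\otimes H^0(C,\cO_C(k\,o))\subseteq H^0(Y,qL+kF).
\]
Let $p_{d,k}(\theta)$, for $0\le k\le k_1$, be the probabilities of the binomial distribution with $k_1$ trials and mean $q\theta/(cd)$. They are positive and continuous in $\theta$. We let $\cU_d$ be the system formed by the series $U_{d,k}$, with the weights $p_{d,k}(\theta)/(q\dim U_{d,k})$. Its class is $\big(1,\theta/(cd)\big)$. We denote its function $S$ by $S_d$.

Now we define $a_n,a_{n-1},\dots,a_2\ge0$, in this order. The number $a_d$ is the largest one such that the system
\[
\cU_{\ge d}=a_n\cU_n+\dots+a_d\,\cU_d
\]
is lc and $a_n+\dots+a_d\le\kappa+1$. Let $Z_d$ be the center of $\cU_{\ge d}$, and let $Z_{n+1}=Y$. We write $\cU=\cU_{\ge2}$. From now on $S$, $\fA_v$, members and thresholds refer to $\cU$. Its class $(t,h)$ is given by $t=\sum a_d$ and $h=\sum a_d\theta/(cd)$, so that
\begin{equation}\label{eq:cost}
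t+\frac{ch}\theta=\sum_{d=2}^na_d\Big(1+\frac1d\Big).
\end{equation}

\begin{lem}\label{lem:chain}
The number $t$ depends continuously on $\theta$. One has $Y=Z_{n+1}\supseteq Z_n\supseteq\dots\supseteq Z_2\supseteq\sigma$. If $a_n+\dots+a_d<\kappa+1$, then $\dim Z_d\le d$.
\end{lem}

\begin{proof}
Let $\cV$ be the finite set given by Lemma \ref{lem:center}(i) for all the series $U_{d,k}$. Then $a_d$ is the minimum of $\kappa+1-\sum_{j>d}a_j$ and of the numbers
\[
\frac{A(v)-\sum_{j>d}a_jS_j(v)}{S_d(v)},\qquad v\in\cV,\quad S_d(v)>0 .
\]
The condition $S_d(v)>0$ does not depend on $\theta$, because all the $p_{d,k}(\theta)$ are positive. So each $a_d$ is continuous. A valuation which is tight for $\cU_{\ge d+1}$ is tight for $\cU_{\ge d}$, which gives the inclusions.

We prove the last assertion by descending induction on $d$. We know that $\dim Z_{d+1}\le d+1$, and we may assume that equality holds. Then no non--zero section in $U_{d,k}$ vanishes on $Z_{d+1}$. This is clear for $d=n$. For $d<n$, $Z_{d+1}$ is an lc center of a member $\Delta$ of $\cU_{\ge d+1}$. The components of its fibre over a general $p\in C$ are $d$--dimensional lc centers of $\Delta|_{X\times\{p\}}$. By Lemma \ref{lem:series}, a section in $U_{d,k}$ which vanishes on $Z_{d+1}$ vanishes on $X\times\{p\}$ for general $p$, so it is zero.

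By assumption, the minimum defining $a_d$ is attained at some $v\in\cV$ with $S_d(v)>0$. This $v$ is tight for $\cU_{\ge d}$. Some non--zero section in one of the $U_{d,k}$ vanishes on its center, so this center does not contain $Z_{d+1}$. It does contain $Z_d$, whence $Z_d\subsetneq Z_{d+1}$.
\end{proof}

\subsection{Singularities at many points}\label{ssec:test}
Fix $\theta$. Let $z_0$ be a non--constant rational function on $C$. Let $z_1,\dots,z_n$ be general linear combinations of $n$ generators of $I_\sigma$ at $\eta$. On a neighborhood $Y^\circ$ of $\eta$ the functions $z_0,\dots,z_n$ are regular and have independent differentials. If $Z$ is one of the $Z_d$ and $\dim Z=d'+1$, then $z_0,\dots,z_{d'}$ give local coordinates at a general point of $Z$.

Given a rational number $y_0>0$ and a closed point $x\in Y^\circ$, we consider the product
\[
\fb_x=\Big((z_0-z_0(x))^{\Lambda/y_0},\dots,(z_n-z_n(x))^{\Lambda/y_n}\Big)^{1/\Lambda},
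\]
where $\Lambda$ is a sufficiently divisible positive integer. For a valuation $w$ whose center contains $x$, the number $w(\fb_x)=\min_iw(z_i-z_i(x))/y_i$ does not depend on $\Lambda$. The monomial valuation with weights proportional to $(y_0,\dots,y_n)$ shows that $\fb_x^D$ is not lc at $x$ if $D>y_0+\kappa$.

\begin{prop}\label{prop:test}
Let $0\le D\le n$, let $P\ge1$ be an integer, and assume that
\begin{equation}\label{eq:P}
\frac{2P}\theta<y_0<D+t+\frac{ch}\theta-\kappa .
\end{equation}
Then for any points $x_1,\dots,x_P\in\sigma\cap Y^\circ$ there is a flag $\cF$ of $\cU$ such that $\fA(\cF)\,\fb_{x_j}^D$ is not lc at $x_j$, for all $j$.
\end{prop}

\begin{proof}
Put $D_d=D+\sum_{i=2}^{d-1}a_i(1+1/i)$ for $2\le d\le n+1$. We prove the following statement by descending induction on $d$.

\smallskip
$(*_d)$ \emph{For any $x_1,\dots,x_P\in Z_d\cap Y^\circ$ there is a flag $\cF$ of $\cU_{\ge d}$ such that $\fA(\cF)\,\fb_{x_j}^{D_d}$ is not lc at $x_j$, for all $j$.}
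\smallskip

The proposition follows from $(*_2)$. The statement $(*_{n+1})$, for the empty system, holds because $D_{n+1}>y_0+\kappa$ by \eqref{eq:cost} and \eqref{eq:P}.

Assume $(*_{d+1})$. If $a_d=0$, then $(*_d)$ follows at once. Otherwise $W=Z_{d+1}$ has dimension at most $d+1$, by Lemma \ref{lem:chain}. The flags of $\cU_{\ge d}$ form a projective variety. So, by (P2), the $P$--tuples in $Y^\circ$ for which a flag as in $(*_d)$ exists form a closed set. As $Z_d\subseteq W$, it is enough to find the flag when $x_1,\dots,x_P$ are \emph{general} points of $W$.

\emph{Step 1: the series already used.} Let $\cF'$ be the flag of $\cU_{\ge d+1}$ given by $(*_{d+1})$. If $W\ne Y$, apply Corollary \ref{cor:sort}(i) to a tight valuation with center $W$, and replace $\cF'$ by the new flag. Then for each $j$ there is a valuation $w_j$, whose center contains $x_j$, such that
\begin{equation}\label{eq:wj}
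\begin{gathered}
A(w_j)<w_j(\fA(\cF'))+D_{d+1}\,\omega_j,\\
\text{where }\ \omega_j=\min\{w_j(\fb_{x_j}),\,w_j(I_W)/\Lambda\}.
\end{gathered}
\end{equation}
If $W=Y$ this holds with $w_j(I_W)=\infty$. We take $\Lambda$ larger than all the numbers $\lambda_i$ defined below.

\emph{Step 2: the new series.} Let $U=U_{d,k}$ and $u=\dim U$. For real $\lambda$, let $U(\lambda)\subseteq U$ consist of the sections whose germ at each $x_j$ lies in the ideal generated by $I_W$ and by the monomials $\prod_i(z_i-z_i(x_j))^{\alpha_i}$ with $\sum\alpha_iy_i\ge\lambda$. For $\lambda\le\Lambda$ these sections have $w_j$--order at least $\lambda\omega_j$.

At $x_j$ the variety $W$ is smooth, with local coordinates among $z_0,\dots,z_d$. Counting monomials in $d+1$ variables, we find for $\lambda>0$
\[
{\rm codim}\,U(\lambda)\le\frac{(\lambda+y_0+\dots+y_d)^{d+1}}{B},\qquad B=\frac{(d+1)!\;y_0\cdots y_d}P .
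\]
Choose a complete flag $(F^i)$ of $U$ which refines the filtration $U(\lambda)$. Then $F^i\subseteq U(\lambda_i)$ for $\lambda_i=(iB)^{1/(d+1)}-(y_0+\dots+y_d)$. Summing over $i$, we see that the product of the base ideals of the $F^i$ has $w_j$--order at least $qu\,G_k\,\omega_j$, where
\[
G_k=\frac{d+1}{d+2}\Big(1-\frac1u\Big)^2\frac{(uB)^{1/(d+1)}}q-\frac{y_0+\dots+y_d}q .
\]
Of course this order is also non--negative.

\emph{Step 3: the estimate.} Call $k$ \emph{good} if $k\ge(1-\epsilon_0)q\theta/(cd)+g$. The binomial distribution has mean $q\theta/(cd)\ge q/n^2$, and its variance is at most its mean. By Chebyshev's inequality, for large $q$ the good values of $k$ have total probability at least $1-\epsilon_0$.

If $k$ is good, then $u\ge(1-\epsilon_0)^2q^{d+1}\theta/(cd\cdot d!)$ by Riemann--Roch. Using $y_0/P>2/\theta$ and \eqref{eq:prod}, we get
\[
\frac{uB}{q^{d+1}}\ge(1-\epsilon_0)^2\,\frac{d+1}d\,\varrho\,\beta_d\beta_{d+1}=(1-\epsilon_0)^2\varrho\Big(\frac{d+1}d\cdot\frac{d+2}{d+1}\Big)^{d+1}.
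\]
Moreover $y_0+\dots+y_d<D_{n+1}\le n+\frac32(\kappa+1)$. Hence
\[
G_k\ge(1-\epsilon_0)\,\varrho^{1/(n+1)}\Big(1+\frac1d\Big)-o(1)\qquad\text{as }q\to\infty,
\]
uniformly in $\theta,\theta_1,k,D,P$ and $y_0$. By \eqref{eq:eps}, for large $q$ the sum of the numbers $p_{d,k}(\theta)G_k$ over the good $k$ is at least $1+1/d$. This is our condition on $q$.

Let $\cF$ be the flag of $\cU_{\ge d}$ formed by $\cF'$ and by the flags of Step 2. Then $w_j(\fA(\cF))\ge w_j(\fA(\cF'))+a_d(1+1/d)\,\omega_j$. Since $D_d\ge0$, \eqref{eq:wj} yields
\[
A(w_j)<w_j(\fA(\cF))+D_d\,\omega_j\le w_j\big(\fA(\cF)\,\fb_{x_j}^{D_d}\big),
\]
which proves $(*_d)$.
\end{proof}

\begin{rem}\label{rem:P}
For $0\le D\le n$, let $P(D)$ be the largest $P\ge1$ for which some rational $y_0$ satisfies \eqref{eq:P}. Put $P(D)=0$ if there is none. In either case
\begin{equation}\label{eq:PD}
2P(D)\ge(t+D-\kappa)\,\theta+ch-2 .
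\end{equation}
We shall apply Proposition \ref{prop:test} to two sets of $P(D)$ points, and combine the two flags by Corollary \ref{cor:sort}(ii). This is the reason for the factor $2$ in \eqref{eq:prod}.
\end{rem}

\subsection{The choice of the parameter}

\begin{lem}\label{lem:theta}
One can choose $\theta_1$ and $\theta\in[e,\theta_1]$ so that $t\le\kappa$, and either $t=\kappa$ or $\theta=e$.
\end{lem}

\begin{proof}
Suppose that $t\ge\kappa$ for some $\theta$. Let $\gamma$ be the threshold of $I_\sigma$, computed by a valuation $v$ with center $\sigma$. One has $\gamma\le n$, as $\sigma$ has codimension $n$. The admissible product $\fA_vI_\sigma^\gamma$ has class $(t+k_0\gamma,h+k_0\gamma)$.

By Proposition \ref{prop:test} with $D=0$ and Corollary \ref{cor:sort}(ii), given $2P(0)$ general points of $\sigma$ there is a member $\Delta$ adapted to $v$ such that $\Delta\cdot I_\sigma^\gamma$ is not lc at any of them. It is lc at $\eta$ by the definition of $\gamma$.

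Fix an integer $m'>m+\kappa+1+nk_0$. We apply Proposition \ref{prop:key} with $m'$ in place of $m$ and with $f^*(K_X+m'L)$ in place of $E$. By \eqref{eq:PD} we have $2P(0)\ge ch-2$, so
\[
(c-1)h\le\deg f^*(K_X+m'L)+nk_0+3 .
\]
Since $c\ge2$ and $h\ge\kappa\theta/(cn)$, this bounds $\theta$ by a constant which does not depend on $\theta_1$.

Take $\theta_1\ge e$ larger than this constant. Then $t<\kappa$ for $\theta=\theta_1$. If $t\le\kappa$ for $\theta=e$, we are done. Otherwise $t=\kappa$ for some $\theta\in[e,\theta_1]$, by the continuity in Lemma \ref{lem:chain}.
\end{proof}

We fix $\theta$ as in the lemma. Then \eqref{eq:PD} gives
\begin{equation}\label{eq:gain}
2P(D)\ge(t+D-\kappa)\,e+ch-2\qquad\text{for }0\le D\le n .
\end{equation}

\section{The last center}\label{sec:last}

By Lemmas \ref{lem:chain} and \ref{lem:theta}, the center $Z_2$ of $\cU$ has dimension at most $2$. So there are two possibilities:
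\begin{enumerate}
\item[(i)] $Z_2=\sigma$;
\item[(ii)] $Z_2$ is a surface $\Gamma$ which contains $\sigma$ and is normal at $\eta$.
\end{enumerate}
We prove \eqref{eq:goal} in each of them. Note that $t+n\le\kappa+n<3n+1\le m$.

\subsection{Case (i)}
Let $v$ be a tight valuation with center $\sigma$. By Proposition \ref{prop:test} with $D=0$ and Corollary \ref{cor:sort}(ii), the product $\fA_v$ satisfies the hypothesis of Proposition \ref{prop:key} with $R=2P(0)$. Its class is $(t,h)$, and $r\le c-1$. So, by \eqref{eq:gain},
\[
\deg E\ge2P(0)+(m-t)e-1-ch\ge(m-\kappa)e-3 ,
\]
and \eqref{eq:goal} holds.

\subsection{A lemma on surfaces}
In case (ii) we let $T\to\Gamma$ be a desingularization which is an isomorphism over $\eta$. We still denote by $\sigma$ the induced section of $T\to C$. On $T$ the divisor $L$ is semiample, and $\delta=L\cdot F\ge1$. For $b\ge0$ we set
\[
D_b=nL+bF-\sigma .
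\]
When $D_b$ is big, we write $D_b=D_b^++D_b^-$ for its Zariski decomposition, and we put $\ell(b)=D_b^+\cdot\sigma$.

\begin{lem}\label{lem:surface}
Let $\nu_1,\dots,\nu_r\ge0$, with $r\le n-2$. Then there is a rational $b>0$ such that $D_b$ is big, $\sigma$ is not a component of $D_b^-$, and
\[
\ell(b)\ge b+\sum_{\nu_i\le b}\nu_i-\frac12 .
\]
\end{lem}

\begin{proof}
Since $D_b\cdot F=n\delta-1>0$, for large $b$ the divisor $D_b$ is big and $D_b^-$ is contained in fibres. Let $b_0\ge0$ be the infimum of the $b>0$ with $D_b$ big.

For rational $b>b_0$, the semiample class $nL+bF$ contains an effective $\mathbb Q$--divisor in which $\sigma$ has coefficient greater than $1$, and one in which it has coefficient $0$. A convex combination of the two has coefficient exactly $1$. Hence $\sigma$ is not a component of $D_b^-$.

For $b>b_0$ set
\[
\xi(b)=D_b^+\cdot F,\qquad G(b)=nD_b^+\cdot L-(D_b^+)^2,\qquad\rho(b)=\#\{i:\nu_i\le b\}.
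\]
Then $\xi(b)\le n\delta-1$, with equality for large $b$. Since $D_b^+\cdot D_b^-=0$, we have
\begin{equation}\label{eq:ell}
\ell(b)=G(b)+b\,\xi(b).
\end{equation}

For $b'>b$ the divisor $D_{b'}^+-D_b^+-(b'-b)F=D_b^--D_{b'}^-$ is effective. So $\xi$ is non--decreasing, and $D_b^+\cdot L$ grows at a rate of at least $\delta$. The volume $(D_b^+)^2$ has derivative $2\xi(b)$ (see \cite{BKS}).

Moreover $\liminf_{b\to b_0}G(b)\ge0$. Indeed, if $b_0>0$ the volume tends to zero, and if $b_0=0$ one uses \eqref{eq:ell} and $\ell(b)\ge0$. Therefore
\[
G(b)\ge\int_{b_0}^b(n\delta-2\xi).
\]
Since $\sum_{\nu_i\le b}\nu_i=b\rho(b)-\int_0^b\rho$, we deduce from \eqref{eq:ell} that
\begin{equation}\label{eq:int}
\ell(b)-b-\sum_{\nu_i\le b}\nu_i\ \ge\ b\big(\xi(b)-1-\rho(b)\big)+\int_{b_0}^b(n\delta-2\xi+\rho).
\end{equation}

The inequality $\xi(b)\ge1+\rho(b)$ holds for large $b$, because $r\le n-2$. Let $b_1$ be the infimum of the $b>b_0$ for which it holds. On $(b_0,b_1)$ we have $\xi<1+\rho$ and $\xi\le n\delta-1$, so the integrand in \eqref{eq:int} is positive there. The integrand is bounded everywhere. As $\xi$ is non--decreasing and $\rho$ is locally constant from the right, there are rational numbers $b>b_1$, arbitrarily close to $b_1$, with $\xi(b)\ge1+\rho(b)$. Any such $b$ close enough to $b_1$ has the required properties.
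\end{proof}

\subsection{Case (ii)}
Let $v_\Gamma$ be a tight valuation with center $\Gamma$. The surface $\Gamma$ is smooth at $\eta$, and the function $z_1$ of \S\ref{ssec:test} is general. So, after shrinking $Y^\circ$, we may assume that $I_\sigma=(z_1)+I_\Gamma$ on $Y^\circ$.

Let $\gamma$ be the threshold of $I_\sigma$. Then $\gamma>0$, since no tight valuation has center $\sigma$. Furthermore $\gamma\le1$. Indeed, if $\Delta$ is a member adapted to $v_\Gamma$, then $\Delta\cdot I_\sigma^\gamma$ is lc at $\eta$, and so is $\Delta\cdot(z_1)^\gamma$ by Lemma \ref{lem:initial}.

We apply Lemma \ref{lem:surface} to the numbers
\[
\nu_i=\max\{0,(\mu_i-h)/\gamma\},
\]
and we fix $b$ accordingly. Put $R_1=\lfloor\gamma\,\ell(b)\rfloor$, and let $\epsilon>0$ be a small rational number.

\subsubsection{Sections containing $\sigma$}\label{sss:sections}
The class $L+F$ is ample on $\Gamma$. Hence there is an effective divisor $\Theta$ on $T$, not containing $\sigma$, with two properties. First, $L+F-\epsilon'\Theta$ is ample for small rational $\epsilon'>0$. Second, a section of the pullback of a line bundle on $\Gamma$ descends to $\Gamma$ if it vanishes on $\Theta$. One may take for $\Theta$ the divisor of a section of a multiple of $L+F$ which lies in the conductor and is non--zero at $\eta$, plus a relatively anti--ample exceptional divisor.

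The $\mathbb Q$--divisor $\mathcal A=D_b^++\epsilon(L+F-\epsilon'\Theta)$ is ample on $T$, and $\mathcal A\cdot\sigma>\ell(b)\ge R_1/\gamma$. With $\zeta=(n+\epsilon)L+(b+\epsilon)F$, we have on $T$
\[
\zeta=\mathcal A+\sigma+D_b^-+\epsilon\epsilon'\Theta .
\]
Let $l$ be a large and divisible integer, and put $k=\lfloor l/\gamma\rfloor+1$. The series $|l\mathcal A|$ restricts onto a complete series on $\sigma$, of degree at least $R_1k+g$. So it has a section which is non--zero on $\sigma$ and vanishes there to order at least $k$ at $R_1$ assigned general points.

Multiply this section by the one with divisor $l(\sigma+D_b^-+\epsilon\epsilon'\Theta)$. The result descends to $\Gamma$ and, by Serre vanishing, lifts to a section $\phi\in H^0(Y,l\zeta)$. By construction,
\begin{equation}\label{eq:phi1}
(\phi)+I_\Gamma=(z_1^l)+I_\Gamma\qquad\text{at }\eta,
\end{equation}
and at each of the assigned points $x$ one has
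\begin{equation}\label{eq:phi2}
\phi\in\big((z_0-z_0(x))^kz_1^l\big)+(z_1^{l+1})+I_\Gamma .
\end{equation}

Let $\fc$ be the base ideal of the series of all sections of $l\zeta$ whose germ at $\eta$ lies in $(z_1^l)+I_\Gamma$. This series contains $\phi$, and we may assume that $l\zeta\otimes I_\Gamma$ is globally generated. Thus, in a neighborhood of $\eta$,
\[
\fc=(z_1^l)+I_\Gamma=I_\sigma^l+I_\Gamma .
\]

\subsubsection{The valuation}
We claim that there is a valuation $v$ with center $\sigma$ such that
\begin{equation}\label{eq:v}
S(v)+\gamma\,v(I_\sigma)=A(v)\qquad\text{and}\qquad v(I_\Gamma)\ge(l+1)\,v(I_\sigma).
\end{equation}
Consider the ideal $\mathfrak d=I_\sigma^{l+1}+I_\Gamma$. Its threshold is at least $\gamma/(l+1)$. For any $\gamma'>\gamma$ there is a flag $\cF$ such that $\fA(\cF)I_\sigma^{\gamma'}$ is not lc at $\eta$. By Corollary \ref{cor:sort}(i) applied to $v_\Gamma$, the product $\fA(\cF^{v_\Gamma})\,\mathfrak d^{\gamma'/(l+1)}$ is not lc at $\eta$ either. So the threshold of $\mathfrak d$ equals $\gamma/(l+1)$.

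A valuation $v$ which computes it has center $\sigma$, and
\[
\frac\gamma{l+1}\,v(\mathfrak d)=A(v)-S(v)\ge\gamma\,v(I_\sigma)\ge\frac\gamma{l+1}\,v(\mathfrak d).
\]
This proves \eqref{eq:v}. It follows that $v(z_1)=v(I_\sigma)$ and $v(\phi)=v(\fc)=l\,v(I_\sigma)$.

\subsubsection{The specializations}
Set $\fA=\fA_v\,\fc^{\gamma/l}$. It is an admissible product with $v(\fA)=A(v)$, and its class is
\[
(\tau,H)=\big(t+\gamma(n+\epsilon),\ h+\gamma(b+\epsilon)\big).
\]
For small $\epsilon$ we have $\tau<m$, since $\gamma\le1$ and $t+n<m$. We show that $\fA$ satisfies the hypothesis of Proposition \ref{prop:key} with $R=2P+R_1$, where $P=P(n\gamma)$.

Let $x_1,\dots,x_P$ be general points of $\sigma$. Apply Proposition \ref{prop:test} with $D=n\gamma$, and then Corollary \ref{cor:sort}(i) to $v_\Gamma$, taking $\Lambda\ge nl$. We get a flag $\cF$ and valuations $w_j$, with centers containing $x_j$, such that
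\[
A(w_j)<w_j(\fA(\cF))+n\gamma\,\omega_j,\qquad\omega_j=\min\{w_j(\fb_{x_j}),\,w_j(I_\Gamma)/\Lambda\}.
\]
Since $z_1(x_j)=0$ and $y_1=n$, we have $w_j(z_1)\ge n\omega_j$. Hence $w_j(\fc)\ge nl\omega_j$, and $\fA(\cF)\,\fc^{\gamma/l}$ is not lc at any $x_j$.

The same holds for a second set of $P$ general points. By Corollary \ref{cor:sort}(ii) there is a member $\Delta$ adapted to $v$ such that $\Delta\cdot\fc^{\gamma/l}$ is not lc at any of the $2P$ points. Take $\phi$ as in \S\ref{sss:sections} for the remaining $R_1$ general points, and consider the specialization
\[
\fA'=\Delta\cdot(\phi)^{\gamma/l}
\]
of $\fA$. It has the required properties:
\begin{enumerate}
\item[(a)] $\fA'$ is lc at $\eta$. Indeed $\Delta\cdot\fc^{\gamma/l}$ is lc at $\eta$, because $\fc\supseteq I_\sigma^l$ there. By \eqref{eq:phi1} and \eqref{eq:v}, Lemma \ref{lem:initial} applies to $v$ with $\fa=(\phi)$ and $\fn=I_\Gamma$.
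\item[(b)] $\fA'$ is not lc at the first $2P$ points, because $(\phi)\subseteq\fc$.
\item[(c)] $\fA'$ is not lc at any of the other $R_1$ points $x$. Otherwise, by \eqref{eq:phi2}, \eqref{eq:v} and Lemma \ref{lem:initial} with $\fn=(z_1^{l+1})+I_\Gamma$, the product $\Delta\cdot\big((z_0-z_0(x))^kz_1^l\big)^{\gamma/l}$ would be lc at $x$. But it contains the fibre through $x$ with coefficient at least $k\gamma/l>1$.
\end{enumerate}

\subsubsection{End of the proof}
For small $\epsilon$, the condition $\mu_i\le H$ is equivalent to $\nu_i\le b$. Since $\mu_i\le h+\gamma\nu_i$ and $r\le c-1$, we have
\[
H+\sum_{\mu_i\le H}\mu_i\le ch+\gamma\Big(b+\epsilon+\sum_{\nu_i\le b}\nu_i\Big)\le ch+\gamma\,\ell(b)+\frac12+\epsilon
\]
by Lemma \ref{lem:surface}. Now we apply Proposition \ref{prop:key} and let $\epsilon\to0$. As $R_1\ge\gamma\,\ell(b)-1$, we obtain
\[
\deg E\ge2P(n\gamma)+(m-t-n\gamma)e-ch-\frac52 .
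\]
By \eqref{eq:gain} with $D=n\gamma$, the right hand side is at least $(m-\kappa)e-\frac92$.

So \eqref{eq:goal} holds in both cases. In view of Lemma \ref{lem:kappa} and \S\ref{ssec:strategy}, this proves Theorem \ref{thm:quot}, and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{AZ} H.~Abban, Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

\bibitem{AS} U.~Angehrn, Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem{BKS} T.~Bauer, A.~K\"uronya, T.~Szemberg, \emph{Zariski chambers, volumes, and stable base loci}, J. Reine Angew. Math. \textbf{576} (2004), 209--233.

\bibitem{Ca} F.~Caucci, \emph{Kobayashi hyperbolicity of complete linear systems on abelian varieties}, arXiv:2512.10082.

\bibitem{Cl} H.~Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 629--636.

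\bibitem{CR} I.~Coskun, E.~Riedl, \emph{Algebraic hyperbolicity of the very general quintic surface in $\PP^3$}, Adv. Math. \textbf{350} (2019), 1314--1323.

\bibitem{De} J.-P.~Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 2, Amer. Math. Soc., 1997, 285--360.

\bibitem{DK} J.-P.~Demailly, J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 525--556.

\bibitem{Ein} L.~Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. \textbf{94} (1988), 163--169.

\bibitem{Fn} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem{FO} K.~Fujita, Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018), 511--521.

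\bibitem{Fu} T.~Fujita, \emph{On polarized manifolds whose adjoint bundles are not semipositive}, Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10}, North-Holland, 1987, 167--178.

\bibitem{Han} J.~Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem{He} S.~Helmke, \emph{On Fujita's conjecture}, Duke Math. J. \textbf{88} (1997), 201--216.

\bibitem{IMRY} A.~Ito, J.~Moraga, D.~Raychaudhury, W.~Yeong, \emph{Hyperbolicity of adjoint linear series on varieties with positive tangent bundle}, arXiv:2511.20827.

\bibitem{JM} S.-Y.~Jow, E.~Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. \textbf{15} (2008), 359--373; arXiv:math/0703299.

\bibitem{Ko} J.~Koll\'ar, \emph{Singularities of pairs}, Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 1, Amer. Math. Soc., 1997, 221--287.

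\bibitem{KS} M.~Kwon, H.~Seo, \emph{Algebraic hyperbolicity of adjoint linear systems on spherical varieties}, arXiv:2508.09414.

\bibitem{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{LZ} S.~Lou, J.~Zhao, \emph{Algebraic hyperbolicity of very general hypersurfaces in projective spaces}, arXiv:2609.15628.

\bibitem{MY} J.~Moraga, W.~Yeong, \emph{A hyperbolicity conjecture for adjoint bundles}, arXiv:2412.01811.

\bibitem{OA} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Ta} S.~Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. \textbf{128} (2006), 1345--1362.

\bibitem{Vo} C.~Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. \textbf{44} (1996), 200--213; correction, ibid. \textbf{49} (1998), 601--611.

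\bibitem{Xu} G.~Xu, \emph{Subvarieties of general hypersurfaces in projective space}, J. Differential Geom. \textbf{39} (1994), 139--172.

\bibitem{Ye} W.~Yeong, \emph{Algebraic hyperbolicity of very general hypersurfaces in products of projective spaces}, Israel J. Math. (2025).

\end{thebibliography}

\end{document}
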